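# Hodge theory and finiteness for embedded minimal surfaces

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Background, notation and an outline of the argument
3. The space of Weierstrass data
4. A monodromy argument
5. Degenerating families
6. Compactness
7. Finiteness
8. The remaining case
9. References

## 1. Introduction

In this paper we apply Hodge theory and functional transcendence to the period problem for minimal surfaces in $\mathbb R^3$. Our aim is to bound the set of its solutions.

Weber and Wolf [WW] solve the period problem in arbitrarily high genus by making two conjugate flat structures conformally equivalent. Their argument does not say how many solutions there are. Once the logarithmic growths of the ends are prescribed, the problem has as many equations as unknowns, so one expects finitely many embedded solutions. The count alone proves nothing: the equations are transcendental, they need not be transverse, and their solutions may escape to the boundary of moduli space.

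We show that solutions never escape, in any genus and for any number of ends. We also prove finiteness for several large classes of surfaces, including all surfaces of genus two. No nondegeneracy is assumed.

### 1.1. The results

Fix $r\ge3$ and $a=(a_1\le\dots\le a_r)$. Let $\mathcal M(g,a)$ be the space of complete, connected, embedded minimal surfaces of finite total curvature and genus $g$, with $r$ horizontal ends of logarithmic growths $a_1,\dots,a_r$, listed from the bottom. We identify surfaces that differ by a translation or a rotation about a vertical axis. The case considered in [WW], with two catenoid ends and all other ends planar, is $a=(-1,0,\dots,0,1)$.

**Theorem A.** *For every $g$ and $a$, the space $\mathcal M(g,a)$ is compact. That is, every sequence in it has a subsequence which, after translations, converges smoothly and with multiplicity one to a surface in $\mathcal M(g,a)$. In particular, the Gauss curvature is bounded in terms of $g$ and $a$.*

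Ros [Ros] proved a weak compactness theorem, in which the limit may split into several surfaces. Splitting does occur when the growths converge without being constant, as in the families of Traizet [Tr1]. Traizet also showed that the necks of such a limit satisfy a balancing condition [Tr2]. Theorem A holds even at those growths for which balanced configurations exist.

Each $M\in\mathcal M(g,a)$ is conformally a compact Riemann surface $C$ with $r$ punctures.

**Theorem B.** *There is a number $N(g,r)$ such that, for every $a$, at most $N(g,r)$ surfaces $M\in\mathcal M(g,a)$ have one of the following properties.*

1. *The Jacobian of $C$ has endomorphism ring $\mathbb Z$.*
2. *$C$ is hyperelliptic.*
3. *$M$ is invariant under a nontrivial rotation about a vertical axis which meets $M$ at least twice, and the quotient of $C$ by this rotation is a sphere.*

Property (1) holds for a very general Riemann surface. Every surface built from orthodisks in [WW] has property (2), and their companions with higher dihedral symmetry have property (3). Up to scale, $a$ has $r-2$ free parameters, so the theorem gives the expected upper bound on dimension in these classes.

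Every curve of genus two is hyperelliptic, and the number of ends is bounded in terms of the genus [MPR3]. This gives the following.

**Corollary.** *There is an absolute constant $N$ such that, up to congruence, at most $N$ complete embedded minimal surfaces of genus two and finite total curvature have any given logarithmic growths. An analytic family of pairwise nonsimilar such surfaces with $r$ ends has at most $r-2$ parameters.*

Finiteness was previously known where there is a classification: in genus zero [LoR], for two ends [Sch], for tori with three ends [Cos], and for three-ended surfaces with enough symmetry [HM], [MW]. Pérez and Ros [PR2] proved that the moduli space has the expected dimension near a surface whose bounded Jacobi fields all come from rigid motions. See [HK] for a survey.

Both theorems rest on two conservation laws, which do not need embeddedness.

**Theorem C.** *Along any path of solutions of the period problem (2.1) with fixed logarithmic growths, the vertical flux of every cycle is constant. The Hodge norm of the horizontal flux is also constant.*

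We do not prove that $\mathcal M(g,a)$ is always finite; §8 describes the one kind of family we cannot exclude. Nor do we settle the Hoffman–Meeks conjecture $r\le g+2$.

### 1.2. The proof

Weierstrass data form an algebraic variety. We take a real analytic family of solutions inside it and pass to the Zariski closure. The Ax–Schanuel theorem implies that the family persists, to first order, when the period conditions are perturbed by the monodromy group of that closure.

The nullity of the Weierstrass forms supplies a contact form. Persistence then forces the Hamiltonian of every such perturbation to vanish on the family. Hodge theory provides a perturbation whose Hamiltonian is a sum of squares. The result is that the flux lies in the part of cohomology where the Hodge structure does not move.

The symplectic nature of the period problem appears in [PR2]. Bounding curvature by flux, and excluding complex families by compactness, are ideas of Meeks, Pérez and Ros [MPR1], [MPR2]. For functional transcendence applied to periods of abelian differentials, see Klingler and Lerer [KL].

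## 2. Background, notation and an outline of the argument

### 2.1. Minimal surfaces

Let $G$ be the Gauss map and $dh$ the height differential. As in [WW], we work with $\alpha=G\,dh$ and $\beta=G^{-1}dh$. The surface is $\operatorname{Re}\int\varphi$, where
$$\varphi=\Big(\tfrac12(\beta-\alpha),\ \tfrac i2(\beta+\alpha),\ dh\Big),\qquad \varphi\cdot\varphi=0 .$$
Its horizontal coordinate $w=x_1+ix_2$ satisfies $dw=\frac12(\bar\beta-\alpha)$.

Let $\mathcal W=\mathcal W(g,a)$ be the space of data $(C,p_1,\dots,p_r,\alpha,\beta,dh)$ with the following properties.

- The form $\alpha$ has double poles at the odd-numbered $p_i$, and $\beta$ has double poles at the even-numbered $p_i$.
- These two forms have no other poles, no residues, and no common zeros.
- We have $\alpha\beta=dh^2$ and $\operatorname{Res}_{p_i}dh=-a_i$.

We include a level structure on $C$, so that $\mathcal W$ is a quasi-projective variety carrying a universal family. Put $P=\{p_1,\dots,p_r\}$. The forms define classes $[\alpha],[\beta]\in H^1(C)$ and $[dh]\in H^1(C\setminus P)$. The period problem is
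$$[\alpha]=\overline{[\beta]},\qquad \operatorname{Re}[dh]=0. \tag{2.1}$$

Let $\mathcal S\subset\mathcal W$ be its solution set. On $\mathcal S$, the class $\operatorname{Im}[dh]$ is the vertical flux, and $[\alpha]$ is the horizontal flux up to a constant factor. Let $\mathcal E\subset\mathcal S$ consist of the embeddings whose ends are numbered from the bottom. It maps onto $\mathcal M(g,a)$.

The growths of a nonplanar embedded surface are ordered, sum to zero, and are not all zero. Thus the bottom growth is negative and the top growth is positive. We use three further facts.

**(M1)** *The set $\mathcal E$ is open and closed in $\mathcal S$.*

This is the usual continuity argument of [LoR]. Two ends of an embedding with equal growth have different asymptotic heights, by the maximum principle at infinity [LaR]. This gives openness. By the maximum principle, a limit of embeddings covers an embedded surface. The covering has one sheet, since the nearby embeddings are connected and their sheets over the two-sided limit are ordered.

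**(M2)** *We have $[\alpha]\ne0$ on $\mathcal E$.* Indeed, the plane and the catenoid are the only embedded surfaces of finite total curvature whose flux is vertical [LoR], [PR1].

**(M3)** (Ros [Ros].) *Let $M_n$ be embedded surfaces of finite total curvature and fixed genus, with $r$ horizontal ends. After passing to a subsequence, there are finitely many sequences of points $q_{i,n}$ and scales $\varepsilon_{i,n}$ with these properties.*

- *The surfaces $(M_n-q_{i,n})/\varepsilon_{i,n}$ converge smoothly, with multiplicity one, to a nonplanar embedded surface $L_i$ of finite total curvature with horizontal ends.*
- *For each large $R$ and all large $n$, the balls $B(q_{i,n},R\varepsilon_{i,n})$ are disjoint.*
- *Outside these balls, $M_n$ consists of $r$ graphs. Each lies over the exterior of finitely many convex disks and contains one end.*

### 2.2. Hodge theory

Write $\Omega(x,y)=\int_Cx\wedge y$ for the cup product. Let $J$ act by $i$ on $H^{1,0}$ and by $-i$ on $H^{0,1}$. The Hodge norm, given by $\|x\|^2=\Omega(Jx,\bar x)$, is the $L^2$ norm of the harmonic representative.

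Consider an algebraic family of pointed curves over a smooth irreducible base. The groups $H=H^1(C)$ and $H^\circ=H^1(C\setminus P)$ form flat algebraic bundles. The *monodromy algebra* is the Lie algebra of the Zariski closure of the monodromy group. The following facts hold for these bundles and for their direct sums.

**(H1)** The connections have regular singularities [De1]. Hence global flat sections and flat subbundles are algebraic, and the differential Galois group is the Zariski closure of the monodromy group.

**(H2)** (Theorem of the fixed part [De2], [SZ].) The global flat sections of $H$, of $\operatorname{End}H$, or of $H^\circ$ form a (mixed) Hodge substructure of each fiber. This structure does not depend on the fiber.

**(H3)** The monodromy algebra of $H$ is semisimple [De2]. At a very general point, the monodromy algebras of $H$ and $H^\circ$ are normalized by the Mumford–Tate group [An]. They are therefore (mixed) Hodge substructures of the endomorphism algebras. By continuity, $J$ normalizes the monodromy algebra of $H$ at every point.

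### 2.3. Tameness and transcendence

We call a set *definable* if it is definable in the o-minimal structure $\mathbb R_{\mathrm{an,exp}}$.

**(T1)** The periods of algebraic families of differentials are definable on the members of a finite definable cover of the base [BM]. A definable set is a finite union of connected real analytic cells [DM]. In a definable family of sets, the number of connected components is bounded.

**(T2)** (Ax–Schanuel theorem [BCFN, Theorem A].) *Let $\mathcal P\to Z$ be an algebraic principal $\mathbf G$-bundle with a flat, possibly irregular, algebraic connection whose leaves are Zariski dense. Assume that $\mathbf G$ is sparse, meaning that no proper analytic subgroup is Zariski dense. Let $V\subset\mathcal P$ be an irreducible subvariety, and let $\mathcal V$ be an irreducible analytic subset of the intersection of $V$ with a leaf. If the projection of $\mathcal V$ is Zariski dense in $Z$, then*
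$$\dim V\ge\dim\mathcal V+\dim\mathbf G .$$

A connected extension of a semisimple group by a unipotent group is sparse. To see this, note that a Zariski dense subalgebra contains the derived algebra, and that the abelianization is a vector group.

### 2.4. An outline of the proof

*Step 1. Cut the solution set into cells.* In §3 we divide $\mathcal S$ into finitely many analytic cells $\Sigma$. Each is Zariski dense in a smooth variety $Y$.

*Step 2. Locate the flux.* In §4 we show that $[dh]$ is flat over $Y$, and that $[\alpha]$ and $[\beta]$ lie in a flat unitary subbundle.

*Step 3. Go to the boundary of $Y$.* In §5 the relation $\alpha\beta=dh^2$ shows that the squared Hodge norm of the flux extends to a bounded algebraic function. This gives Theorem C.

*Step 4. Use embeddedness.* In §6 the conservation laws rule out the splitting in (M3). This gives Theorem A.

*Step 5. Apply Liouville's theorem.* In §7 we show that $[\alpha]\otimes[\beta]$ is bounded in the classes of Theorem B. Every algebraic curve in $Y$ then parametrizes embedded surfaces, and Theorem A forces them all to be congruent.

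## 3. The space of Weierstrass data

### 3.1. Cells

By (T1), the sets $\mathcal S$ form a definable family as $a$ varies. By (M1), each $\mathcal E$ is a union of components of $\mathcal S$.

**Lemma 3.1.1.** *The set $\mathcal S$ is a finite union of connected definable analytic cells $\Sigma$, each contained and Zariski dense in a smooth irreducible locally closed subvariety $Y\subset\mathcal W$. Given finitely many constructible subsets of $\mathcal W$, we may take each $Y$ to be contained in or disjoint from each of them.*

*Proof.* Start with any analytic cell decomposition. The Zariski closure of a cell is irreducible, and every nonempty open subset of the cell is Zariski dense in it. Choose a smooth dense open subset $Y$ of this closure that is compatible with the constructible sets. The part of the cell outside $Y$ has smaller dimension. Subdivide, and induct on the dimension. ∎

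From now on, $(\Sigma,Y)$ denotes such a pair.

### 3.2. A bilinear relation

The residues of $\varphi$ are constant on $\mathcal W$, so the derivatives of its periods lie in $H^1(C)$.

**Lemma 3.2.1.** *Let $\delta_1,\delta_2$ be two derivatives in a holomorphic family of points of $\mathcal W$. Then*
$$\sum_{j=1}^3\Omega(\delta_1[\varphi_j],\delta_2[\varphi_j])=0 .$$

*Proof.* Put $\Phi=\int\varphi$, and differentiate with the value of $G$ held fixed. Then $\delta_k\Phi$ is a multivalued meromorphic function with periods $\delta_k[\varphi]$. By the reciprocity law for differentials of the second kind, our sum is a constant multiple of the sum of the residues of $\delta_1\Phi\cdot d(\delta_2\Phi)$.

Near a given point, choose a coordinate $\zeta$ depending holomorphically on the parameters. Let $\delta_k^0$ denote differentiation at fixed $\zeta$, and let a prime denote $\partial_\zeta$. Then $\delta_k\Phi=\delta^0_k\Phi+\xi_k\Phi'$ with $\xi_k$ meromorphic. Nullity gives
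$$\Phi'\cdot\Phi'=\Phi'\cdot\Phi''=\Phi'\cdot\delta_k^0\Phi'=0,$$
and therefore
$$\delta_1\Phi\cdot(\delta_2\Phi)'=\delta_1^0\Phi\cdot\delta_2^0\Phi'+\big(\xi_2\,\delta_1^0\Phi\cdot\Phi'\big)'.$$
So the residue vanishes if both $\delta_k^0\Phi$ are holomorphic.

Away from the ends this is automatic. At an odd end, choose $\zeta=1/\int\alpha$. Then $\int\alpha$ does not vary, $\int\beta$ is holomorphic, and $\int dh+a_i\log\zeta$ is holomorphic. Thus $\delta_k^0\Phi$ is again holomorphic. At an even end, exchange $\alpha$ and $\beta$. ∎

## 4. A monodromy argument

### 4.1. The flat part of the Hodge bundle

**Definition 4.1.1.** Let $U^{1,0}$ be the largest flat subbundle of $H$ contained in $H^{1,0}$, and put $U=U^{1,0}\oplus\overline{U^{1,0}}$.

Thus $U^{1,0}$ consists of the classes which stay holomorphic under parallel transport; it is Fujita's flat summand [Fu]. Its formation commutes with direct sums and with dominant changes of base. Both $J$ and the Hodge norm are flat on $U$.

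**Lemma 4.1.2.** *Let $\mathfrak m$ be the monodromy algebra of $H$. At each point there is an $X\in\mathfrak m$ such that $\Omega(Xx,x)\ge0$ for all real $x$, with equality exactly when $x\in U$. Moreover, $U$ is a sum of isotypic components of the $\mathfrak m$-module $H$.*

*Proof.* Pass to a finite cover on which the Zariski closure of the monodromy is connected. By (H3), $\operatorname{ad}J$ is a derivation of the semisimple algebra $\mathfrak m_{\mathbb R}$. It therefore equals $\operatorname{ad}X$ for some $X\in\mathfrak m_{\mathbb R}$. Then $K=J-X$ commutes with $\mathfrak m$. In particular, $X$ commutes with $J$, so both $X$ and $K$ are skew-adjoint for the Hodge metric.

Split the eigenspaces of $K$ into irreducible $\mathfrak m$-modules $W$, and write $K=i\mu$ on $W$. Each $W$ is invariant under $J=X+K$; let its Hodge numbers be $p$ and $q$. Since $X$ has trace zero on $W$,
$$\mu=\frac{p-q}{p+q}.$$
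Hence $X=JD$, where the self-adjoint operator $D$ acts by $1-\mu$ on $W^{1,0}$ and by $1+\mu$ on $W^{0,1}$. It is positive definite on $W$ if $pq>0$, and zero on $W$ otherwise. Also $\Omega(Xx,x)=\langle Dx,x\rangle$ for real $x$.

The endomorphism $K$ extends to a flat one, which commutes with $J$ everywhere by (H2). Its $i$-eigenspace is therefore a flat subbundle of $H^{1,0}$. Conversely, $X$ commutes with $\mathfrak m$ on any flat subbundle of $H^{1,0}$, and so vanishes there by semisimplicity. Thus $\ker X=U$.

Finally, whether $X$ vanishes on $W$ depends only on the isomorphism class of $W$. This gives the last assertion. ∎

The rest of this section proves the following.

**Theorem 4.1.3.** *Over $Y$, the class $[dh]$ is flat, and the classes $[\alpha]$ and $[\beta]$ lie in $U$.*

### 4.2. Complexifying the period problem

Parametrize an open subset of $\Sigma$ by the real points $\Delta_{\mathbb R}$ of a polydisk $\Delta$. Extend the parametrization to a holomorphic map $\sigma:\Delta\to Y$.

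The conjugate variety $Y^\dagger$ carries the conjugate curves $C^\dagger$ and the conjugate forms $\varphi^\dagger$. The map
$$s\mapsto\big(\sigma(s),\sigma(\bar s)^\dagger\big)\in Y\times Y^\dagger$$
is holomorphic. Let $Z$ be the Zariski closure of its image. It is irreducible and dominates $Y$.

We may replace $Z$ by a smooth dense open subset or by a finite étale cover, shrinking $\Delta$ about a real point as needed. The image of $\Delta_{\mathbb R}$ remains Zariski dense.

For the rest of §4, put
$$H=H^1(C)\oplus H^1(C^\dagger),$$
and let $\Omega$ be the sum of the two cup products. Define $H^\circ$ in the same way, and trivialize both bundles on the universal cover of $Z$. Set
$$\Psi_j=i\big([\varphi_j],[\varphi_j^\dagger]\big),\qquad j=1,2,3.$$
Then $\Psi_1$ and $\Psi_2$ take values in $H$. The class $\Psi_3$ takes values in the affine subspace of $H^\circ$ determined by the growths. We identify this affine space with $H$ by taking $\Psi_3(0)$ as origin.

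Over $\Delta_{\mathbb R}$, the curves $C$ and $C^\dagger$ are the same surface with opposite orientations. Hence $\Lambda=\{(x,-x)\}$ is a Lagrangian subspace of $H$. The period conditions say that the $\Psi_j$ are real on $\Delta_{\mathbb R}$ and lie in $\Lambda$ there. By analytic continuation,
$$\Psi_j(\Delta)\subset\Lambda. \tag{4.1}$$

Lemma 3.2.1, applied to both factors, shows that $\sum_j\Omega(\Psi_j,d\Psi_j)$ is closed on the universal cover of $Z$. Let $E$ be its primitive with $E(0)=0$. By (4.1), $E$ vanishes on $\Delta$.

Let $\mathbf J$ be the algebraic group of triples $(S,u,c)\in\operatorname{Sp}(H)\times H\times\mathbb C$, acting on $H^3\times\mathbb C$ by
$$(x_1,x_2,x_3,e)\mapsto\big(Sx_1,\ Sx_2,\ u+Sx_3,\ e+c+\Omega(u,Sx_3)\big).$$
This action preserves the contact form
$$\kappa=de-\sum_j\Omega(x_j,dx_j).$$

After shrinking $Z$, choose an algebraic symplectic frame of the cohomology bundle. Let $\Pi\in\operatorname{Sp}(H)$ be its period matrix, normalized by $\Pi(0)=1$. Then $\Psi_j=\Pi y_j$ for $j=1,2$, with $y_j$ algebraic on $Z$. The multivalued map $\mathcal F=(\Pi,\Psi_3,E)$ into $\mathbf J$ satisfies
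$$\mathcal F^{-1}d\mathcal F=\Big(\Pi^{-1}d\Pi,\ \ \Pi^{-1}d\Psi_3,\ \ \sum_{j=1}^2\Omega(\Psi_j,d\Psi_j)\Big).$$
All three entries are algebraic, because the Gauss–Manin connection is algebraic. So the graph of $\mathcal F$ is a leaf of a flat algebraic connection on $Z\times\mathbf J$.

The Zariski closure $\mathcal P$ of this leaf is a principal bundle under the differential Galois group $\mathbf G\subset\mathbf J$, which acts on the left. After a finite cover, $\mathbf G$ is connected. By (H1), its image in $\operatorname{Sp}(H)\ltimes H$ is the Zariski closure of the affine monodromy. By (H3), its image in $\operatorname{Sp}(H)$ is semisimple. The kernel of $\mathbf G\to\operatorname{Sp}(H)$ is unipotent, so $\mathbf G$ is sparse. Write $\mathfrak g$ for its Lie algebra.

### 4.3. Vanishing of the Hamiltonians

**Lemma 4.3.1.** *For every $(X,u,c)\in\mathfrak g$, the following identity holds on $\Delta$:*
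$$c+2\Omega(u,\Psi_3)+\sum_{j=1}^3\Omega(X\Psi_j,\Psi_j)=0. \tag{4.2}$$

*Proof.* Let $V\subset\mathcal P$ be the Zariski closure of the graph of $\mathcal F|_\Delta$. On a dense Zariski open subset of $V$, the horizontal vectors tangent to $V$ form an integrable distribution of constant rank $k$. Choose a point $p$ of the graph in this subset.

The integral manifold through $p$ contains the germ of the graph, so its projection to $Z$ is Zariski dense. By (T2), $\dim V\ge k+\dim\mathbf G$. It follows that
$$T_p\mathcal P=T_pV+T_p(\text{leaf}).$$

Now consider the equivariant algebraic map
$$\Theta:\mathcal P\to H^3\times\mathbb C,\qquad \Theta(z,\gamma)=\gamma\cdot\big(y_1(z),y_2(z),0,0\big).$$
On the leaf it equals $(\Psi_1,\Psi_2,\Psi_3,E)$, so $\Theta^*\kappa$ vanishes on the leaf by the definition of $E$. By (4.1) and Zariski density, $\Theta(V)\subset\Lambda^3\times\{0\}$, so $\Theta^*\kappa$ also vanishes on $V$.

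Thus $\Theta^*\kappa$ vanishes on all of $T_p\mathcal P$. Evaluating it on the vector generated by $(X,u,c)$ gives (4.2) at $p$. Such points $p$ are dense in the graph. ∎

*Proof of Theorem 4.1.3.* We first treat the vertical flux. By (4.2), $\mathfrak g$ contains no element $(0,0,c)$ with $c\ne0$. Let $T\subset H$ consist of the vectors $u$ such that $(0,u,c)\in\mathfrak g$ for some $c$. Since
$$[(0,u,c),(0,u',c')]=(0,0,2\Omega(u,u')),$$
the subspace $T$ is isotropic.

Consider the elements of the monodromy algebra of $H^\circ$ which vanish on $H$. By (H3), at a very general point they form a Hodge substructure of $\operatorname{Hom}(H^\circ/H,H)$. The space $T$ is obtained by evaluating them on the real vector of growths in $H^\circ/H$. Hence $T$ is defined over $\mathbb R$ and invariant under $J$. Since $\Omega(Ju,u)>0$ for real $u\ne0$, isotropy forces $T=0$.

Therefore $\mathfrak g\cong\mathfrak m$ is semisimple, and its affine action has a fixed point. In other words, $H^\circ$ has a global flat section with the same residues as $\Psi_3$. By (H2), we can choose this section in the Hodge filtration $F^1$. After subtracting a global flat holomorphic class, we can also make it real.

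A real class in $F^1$ is determined by its residues. The section therefore equals $\Psi_3$ on $\Delta_{\mathbb R}$. Both are algebraic, so they agree on all of $Z$. Thus $[dh]$ is flat, and $\Psi_3=0$ in our normalization.

We turn to the horizontal flux. All elements of $\mathfrak g$ now have the form $(X,0,c)$. The entry $c$ is a character of a semisimple algebra, so it vanishes. Equation (4.2) becomes
$$\Omega(X\Psi_1,\Psi_1)+\Omega(X\Psi_2,\Psi_2)=0\qquad\text{for all }X\in\mathfrak m .$$
At points of $\Delta_{\mathbb R}$ both classes are real, and Lemma 4.1.2 gives $\Psi_1,\Psi_2\in U$. Hence $[\alpha],[\beta]\in U$ on a Zariski dense subset of $Y$. By (H1), this holds on all of $Y$. ∎

## 5. Degenerating families

### 5.1. Restriction to a component

We return to $H=H^1(C)$. Let $B\to Y$ be a morphism from a smooth algebraic curve, and let $t$ be a parameter at a puncture of $B$.

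After a base change, the pointed curves $C_t$ extend to a stable curve $C_0$. Extra marked sections are allowed. Let $C_v$ be the normalized components of $C_0$.

**Lemma 5.1.1.** *Let $\eta_t$, for $t\ne0$, be a holomorphic family of differentials with at most simple poles at the marked points and with locally constant periods. Then $\eta_t$ extends holomorphically to $t=0$, with at most simple poles at the nodes and marked points.*

*Proof.* The family is a section, over the punctured disk, of the vector bundle of logarithmic differentials. Suppose it is unbounded. Dividing by its norm and passing to a limit gives a nonzero logarithmic differential on $C_0$. This limit has zero period on every closed curve avoiding the nodes and marked points. It is then holomorphic and exact on each $C_v$, hence zero. This contradiction shows that the section is bounded, so it extends. ∎

The local monodromy is unipotent and preserves the Hodge norm on $U$. It is therefore trivial on $U$. By the Picard–Lefschetz formula, an invariant real class $x$ satisfies
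$$\sum_e k_e\,x(\gamma_e)^2=0,$$
where the $\gamma_e$ are the vanishing cycles and $k_e>0$. So classes in $U$ vanish on all vanishing cycles. They restrict to classes on the components, by linear maps
$$\rho_v:U\to H^1(C_v),\qquad \Omega(x,y)=\sum_v\Omega(\rho_vx,\rho_vy). \tag{5.1}$$

By Lemma 5.1.1, a flat holomorphic form converges on each $C_v$. Its limit has no residues, so it is holomorphic. Thus $\rho_v$ commutes with $J$.

**Lemma 5.1.2.** *For each $v$, the product $\|\rho_v[\alpha]\|\,\|\rho_v[\beta]\|$ stays bounded as $t\to0$.*

*Proof.* Let $m_v,n_v,l_v$ be the orders in $t$ of $\alpha,\beta,dh$ along $C_v$. By Theorem 4.1.3 and Lemma 5.1.1, $l_v\ge0$. The relation $\alpha\beta=dh^2$ gives $m_v+n_v=2l_v\ge0$.

Integrate over a basis of cycles of $C_v$ avoiding the nodes and marked points. This gives $\rho_v[\alpha]=O(|t|^{m_v})$ and $\rho_v[\beta]=O(|t|^{n_v})$. ∎

### 5.2. Proof of Theorem C

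Since $J$ is flat on $U$, the function
$$\mathcal N=\Omega(J[\alpha],[\beta])$$
is algebraic on $Y$. On $\Sigma$ it equals $\|[\alpha]\|^2$. Near a puncture of any curve $B\to Y$, formula (5.1) gives
$$\mathcal N=\sum_v\Omega\big(J\rho_v[\alpha],\rho_v[\beta]\big),$$
which is bounded by Lemma 5.1.2. So $\mathcal N$ is constant on every such curve, and therefore on $Y$.

Thus $\|[\alpha]\|$ and $[dh]$ are constant on each cell. On a small definable neighborhood in $\mathcal S$, they consequently take only finitely many values. Being continuous, they are locally constant. ∎

We need one more consequence of the flatness of $[dh]$.

**Lemma 5.2.1.** *Every sequence in $Y$ has a subsequence for which there is a finite set $A$ with the following property. If $\gamma_n\subset C_n\setminus P_n$ are core curves of annuli whose moduli tend to infinity, then $\int_{\gamma_n}dh\in A$ for large $n$.*

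*Proof.* Choose a normal compactification $\overline Y$ which maps to the moduli space of stable pointed curves. Pass to a subsequence converging in $\overline Y$. By normality, the limit has arbitrarily small neighborhoods whose intersections with $Y$ are connected.

On such an intersection, the finitely many vanishing cycles vary continuously. The periods of $dh$ on them therefore form a fixed finite set. For large $n$, the curve $\gamma_n$ is trivial, is a loop around a puncture, or is homotopic to a vanishing cycle. ∎

## 6. Compactness

We now prove Theorem A. Given a sequence $M_n\in\mathcal M(g,a)$, we may assume that its Weierstrass data lie in a single cell. Then $\|[\alpha]\|$ is constant along the sequence.

Apply (M3). We call the limits $L_i$ *pieces*. We call the $r$ graphs *sheets*, and number them by their ends. By the maximum principle for $G$ or $1/G$, the slopes of the sheets are as small as we please when $R$ is large. Our task is to show that there is only one piece.

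### 6.1. The scale and position of the pieces

The top end of $L_i$ has growth $b_i>0$. A loop around it gives core curves in $M_n$ of annuli with moduli tending to infinity. Their vertical flux is $2\pi\varepsilon_{i,n}(b_i+o(1))$. By Lemma 5.2.1, these nonzero numbers lie in a finite set, after passing to a subsequence.

Hence the scales are bounded above and below, and we may take every $\varepsilon_{i,n}=1$. The centers of distinct pieces then drift infinitely far apart. By interior estimates on the sheets, the $M_n$ have uniformly bounded curvature.

**Lemma 6.1.1.** *The ends of a piece are attached, in order, to consecutive sheets.*

*Proof.* After passing to a subsequence, the horizontal distance between any two centers is either bounded or tends to infinity. About the center of the given piece, take a horizontal circle of large fixed radius, enclosing all holes that stay at bounded horizontal distance.

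For large $n$, this circle avoids the holes of every sheet. It can be joined to infinity by a ray which also avoids them. Over the circle, all $r$ sheets are therefore present, in the same order as at infinity.

A sheet lying between two sheets attached to the piece thus passes at bounded distance from its center. By smooth convergence, it too is one of the ends of that piece. Distinct ends lie in distinct sheets, since sheets are graphs. ∎

### 6.2. Two pieces cannot share two sheets

If two pieces share two sheets, then by Lemma 6.1.1 they share two consecutive sheets. Their horizontal distance $D_n$ tends to infinity, because the sheets have bounded slope.

Form a closed curve $\gamma_n$ which runs from the first piece to the second along one of these sheets and returns along the other. We take it to lie over a straight segment, apart from detours of bounded total length around holes and inside the two pieces.

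If $\delta$ bounds the slopes, then $\alpha=-2\,dw+O(\delta^2)|dw|$ on the odd sheet and $\alpha=O(\delta^2)|dw|$ on the even sheet. For small $\delta$ and large $n$, this gives
$$\Big|\int_{\gamma_n}\alpha\Big|\ge D_n .$$

Let $\eta_n$ be the harmonic representative of $[\alpha]$. Cover $\gamma_n$ by $O(D_n)$ intrinsic disks of a fixed small radius, whose doubles have bounded overlap. Since the curvature is bounded, the mean value inequality and the Cauchy–Schwarz inequality give
$$\Big|\int_{\gamma_n}\alpha\Big|=\Big|\int_{\gamma_n}\eta_n\Big|\le \mathrm{const}\cdot D_n^{1/2}\,\|[\alpha]\| .$$
The two estimates contradict the constancy of $\|[\alpha]\|$.

### 6.3. Two pieces cannot share one sheet

Suppose there is more than one piece. Since $M_n$ is connected, two of them share a sheet, say the $j$-th. By §6.2 and Lemma 6.1.1, this sheet is the top end of one and the bottom end of the other, and it meets no third piece. Let $b>0>b'$ be the growths of these two limiting ends.

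The sheet has two boundary curves, and each separates $M_n$. So $\alpha$ and $\beta$ have no periods on the sheet, and $F=\int\alpha$ is single valued there.

We compute the residue of $F\beta$ at an end of growth $c$. If $\alpha$ has the pole, choose the coordinate with $F=1/\zeta$. Then
$$\beta=\frac{dh^2}{\alpha}=\big(-c^2+O(\zeta)\big)\,d\zeta,$$
so the residue is $-c^2$. If $\beta$ has the pole, integration by parts gives $+c^2$.

Apply the residue theorem on the sheet to $dh$ and to $F\beta$. The integral of $F\beta$ over a boundary curve does not depend on the additive constant in $F$. It therefore converges to the corresponding integral on the piece. In the limit we obtain
$$a_j=b+b',\qquad a_j^2=b^2+b'^2 .$$
Hence $bb'=0$, a contradiction.

There is thus exactly one piece, and all sheets are annuli. The piece has genus $g$ and $r$ ends, and its growths are $a$ by convergence of the flux. This proves Theorem A. ∎

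## 7. Finiteness

### 7.1. A criterion for rigidity

Call a cell $\Sigma\subset\mathcal E$ *rigid* if all of its points give the same element of $\mathcal M(g,a)$.

**Lemma 7.1.1.** *Let $\Sigma\subset\mathcal E$. If $\|[\alpha]\|\,\|[\beta]\|$ is bounded on every algebraic curve $B\to Y$, then $\Sigma$ is rigid.*

*Proof.* Join two points $z_0,z_1\in\Sigma$ by an irreducible algebraic curve in $Y$, and let $B$ be its normalization. Bounded subharmonic functions on $B$ are constant.

The tensor $[\alpha]\otimes[\beta]$ is a bounded holomorphic section of the flat unitary bundle $U\otimes U$. Its squared norm is subharmonic, hence constant, and so the section is flat. It is nonzero by (M2). On the universal cover $\widetilde B$ we can therefore write
$$[\alpha]=f\,[\alpha](z_0),\qquad [\beta]=f^{-1}[\beta](z_0),$$
with $f$ holomorphic and nowhere zero.

The data $(f^{-1}\alpha,\,f\beta,\,dh)$ have constant periods. They solve (2.1) at every point of $\widetilde B$, and by (M1) they all lie in $\mathcal E$. Since the monodromy is unitary on $U$, a deck transformation multiplies $f$ by a constant of modulus one. This merely rotates the surface. Likewise $|f|=1$ over $z_1$.

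For these modified data, let $F$ be the primitive of $\alpha$ near $p_1$ with $\operatorname{Res}_{p_1}F\,dh=0$. This normalization is possible because $a_1\ne0$. Put
$$c_j=\operatorname{Res}_{p_1}F^j\,dh,\qquad j\ge2 .$$
The $c_j$ are holomorphic on $\widetilde B$, and their moduli descend to $B$. They are integrals over a compact loop around the bottom end, so they are continuous under smooth convergence. By Theorem A, each $|c_j|$ is bounded. Hence each $c_j$ is constant.

The $c_j$ are the remaining Laurent coefficients of $dh$ in the coordinate $1/F$. So all the surfaces in the family have the same bottom end up to translation. By analytic continuation, they coincide up to translation. ∎

By Lemma 5.1.2, the hypothesis of Lemma 7.1.1 follows from this condition:

> $(*)$ At every degeneration as in §5.1, there are a flat subbundle $U'\subset U$ containing $[\alpha]$ and $[\beta]$, and a component $C_v$, such that $\rho_v$ is injective on $U'$.

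### 7.2. Jacobians without extra endomorphisms

**Lemma 7.2.1.** *Let $\Sigma\subset\mathcal E$. If the closure of $Y$ in $\mathcal W$ contains a point whose Jacobian has endomorphism ring $\mathbb Z$, then $\Sigma$ is rigid.*

*Proof.* Pass to a finite cover of $Y$ on which the Zariski closure of the monodromy is connected. The flat rational endomorphisms of $H$ form a semisimple algebra. By (H2), the Hodge circle acts on this algebra by automorphisms. The circle is connected, so it fixes the center.

The center thus consists of rational endomorphisms of the Jacobians. These specialize injectively to every point in the closure of $Y$, so the center is $\mathbb Q$. Hence $H$ has just one isotypic component. By Lemma 4.1.2, either $U=0$ or $U=H$.

The first case contradicts (M2) and Theorem 4.1.3. In the second, the period matrix is constant, so by Torelli's theorem all the curves over $Y$ are isomorphic. Every stable limit then has a component of genus $g$, and $(*)$ holds. ∎

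### 7.3. Cyclic covers of the sphere

Let $\mathcal K_2\subset\mathcal W$ be the hyperelliptic locus. Let $\mathcal K_3\subset\mathcal W$ consist of the data admitting an automorphism $\tau$ with these properties:

- the quotient $C/\tau$ is a sphere;
- $\tau$ fixes all the $p_i$ and at least two other points;
- $\tau^*\alpha=\chi\alpha$ and $\tau^*\beta=\bar\chi\beta$ for a root of unity $\chi\ne1$.

Both sets are constructible. They contain the data of the surfaces with properties (2) and (3) of Theorem B, respectively. The proof of the next lemma uses the idea behind Pirola's rigidity theorem for hyperelliptic curves in abelian varieties [Pi].

**Lemma 7.3.1.** *Let $\Sigma\subset\mathcal E$. If $Y\subset\mathcal K_2$ or $Y\subset\mathcal K_3$, then $\Sigma$ is rigid.*

*Proof.* We verify $(*)$. After a base change, the family over the punctured disk carries the automorphism $\tau$ and a section $o$ of fixed points, which we mark. In the hyperelliptic case, $\tau$ is the hyperelliptic involution and $\chi=-1$. Let subscripts denote eigenspaces of $\tau^*$, and put
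$$U'=U_\chi+U_{\bar\chi}.$$
This bundle contains $[\alpha]$ and $[\beta]$.

We first claim that $U^{1,0}_\chi$ and $U^{1,0}_{\bar\chi}$ are both nonzero. For $\chi=-1$ this follows from $U\ne0$. In $\mathcal K_3$, it is enough to show that neither $[\alpha]$ nor $[\beta]$ has type $(1,0)$.

Suppose $[\alpha]$ does. Then $\alpha=\omega+dF$, where $\omega$ is holomorphic and $F$ has simple poles exactly at the odd ends. Adjust $F$ by a constant so that $\tau^*F=\chi F$. Then $F$ vanishes at every other fixed point of $\tau$. It has $\lceil r/2\rceil$ poles and at least $\lfloor r/2\rfloor+2$ zeros, which is impossible. The argument for $\beta$ is the same, and the claim follows.

For a flat holomorphic form $\omega\in U'$, put $F_\omega=\int_o\omega$. The periods of $\omega$ are constant, so $dF_\omega$ is a well-defined holomorphic one-form on the total space over the punctured disk.

If $\omega\in U_\chi^{1,0}$ and $\omega'\in U^{1,0}_{\bar\chi}$, then $dF_\omega\wedge dF_{\omega'}$ is invariant under $\tau$. Write it as $dt\wedge\eta$. On each fiber, $\eta$ is an invariant holomorphic differential. It descends to the sphere and so vanishes. Since both eigenspaces are nonzero, it follows that
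$$dF_\omega\wedge dF_{\omega'}=0\qquad\text{for all flat holomorphic }\omega,\omega'\in U'. \tag{7.1}$$

Each local branch of $F_\omega$ extends holomorphically across the smooth points of $C_0$. Indeed, $\omega$ is bounded away from the nodes by Lemma 5.1.1. In a neck it has zero period and is bounded on both boundary circles. Its Laurent expansion then shows that its primitive has bounded oscillation across the neck. Going around $t=0$ changes the path of integration only by vanishing cycles, on which $\omega$ has no period. So $F_\omega$ is bounded and single valued near such a point, and it extends.

Fix a nonzero flat holomorphic form $\omega_0\in U'$. By (5.1), there is a component with $\rho_v\omega_0\ne0$. Near a general point of $C_v$, the functions $(F_{\omega_0},t)$ are coordinates. By (7.1), each $F_\omega$ is independent of $t$ in these coordinates, and so is
$$\frac{\omega}{\omega_0}=\frac{\partial F_\omega}{\partial F_{\omega_0}}.$$
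If $\rho_v\omega=0$, this ratio vanishes at $t=0$, and therefore $\omega=0$. Thus $\rho_v$ is injective on the holomorphic part of $U'$. Since it is real and commutes with $J$, it is injective on $U'$. ∎

### 7.4. Proof of Theorem B

Choose the cells in Lemma 3.1.1 compatibly with $\mathcal K_2$ and $\mathcal K_3$.

Let $M$ have property (1), and let $z\in\mathcal E$ represent it. By Lemma 7.2.1, every cell whose closure contains $z$ is rigid. So all points of $\mathcal S$ near $z$ represent $M$. The data representing $M$ also form a closed set, and hence a union of components of $\mathcal S$.

For $k=2,3$, Lemma 7.3.1 shows that $\mathcal E\cap\mathcal K_k$ is a finite union of rigid cells. Each of its components therefore represents a single surface. By (M1), these are also components of $\mathcal S\cap\mathcal K_k$.

The number of surfaces in Theorem B is thus at most the total number of components of $\mathcal S$, $\mathcal S\cap\mathcal K_2$ and $\mathcal S\cap\mathcal K_3$. By (T1), this number is bounded independently of $a$. ∎

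## 8. The remaining case

We expect $\mathcal M(g,a)$ to be finite in every case. The arguments above show what a failure would require.

**Proposition 8.1.** *Suppose $\mathcal M(g,a)$ is infinite. Then there is a nonrigid cell $\Sigma\subset\mathcal E$, and its variety $Y$ has all of the following properties.*

1. *The class $[dh]$ is flat, and $[\alpha],[\beta]\in U$, where $2\le\operatorname{rank}U^{1,0}\le g-1$.*
2. *Every Jacobian over $Y$ has endomorphism ring larger than $\mathbb Z$.*
3. *Along some curve in $Y$, the product $\|[\alpha]\|\,\|[\beta]\|$ tends to infinity at a stable limit with at least two components of positive genus.*

*Proof.* There are finitely many cells, so one of them is not rigid. Lemma 7.2.1 gives (2).

By Lemma 7.1.1, the product in (3) is unbounded at some puncture. It tends to infinity there, because the periods are meromorphic in a flat frame of $U$. By (5.1) and Lemma 5.1.2, this is impossible if only one component has positive genus. This proves (3).

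In (1), the statements about the flux are Theorem 4.1.3. Rank zero is excluded by (M2). In rank one, any component with $\rho_v\ne0$ satisfies $(*)$. In rank $g$, condition $(*)$ follows from Torelli's theorem. ∎

In such a family, one component of the limit would carry large periods of $G\,dh$, and a different component would carry large periods of $G^{-1}dh$. We know of no example.
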